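\documentclass{amsart}
\usepackage{amssymb,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\sL}{\mathscr L}
\newcommand{\sH}{\mathscr H}
\newcommand{\sE}{\mathscr E}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\bD}{\mathbf D}
\newcommand{\bV}{\mathbf V}
\newcommand{\br}{\mathbf r}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fX}{\mathfrak X}
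\newcommand{\fL}{\mathfrak L}
\newcommand{\Nm}{\mathbf N}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title{The $p$-adic Gross--Zagier theorem for eigenforms of finite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $p$-adic Gross--Zagier formula, with its exact constant, for every non-critical eigenform of finite slope, even weight and trivial character, and for every imaginary quadratic field $K$ satisfying the Heegner hypothesis. The prime $p$ is arbitrary, and may be split, inert or ramified in $K$. Nothing is assumed about the Galois image, the class number or the parity of the discriminant. We control the local heights above $p$ by means of overconvergent differentials of the third kind when the weight is large compared with the slope, and then propagate the formula along the eigencurve.
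\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be any prime. Let $K$ be an imaginary quadratic field with discriminant $D<0$ and quadratic character $\epsilon$. Write $D=p^\nu D_0$ with $p\nmid D_0$, and put $u=\#\cO_K^\times/2$. Let
$$f=\sum_{n\ge1}a_n(f)q^n\in S^{\rm new}_{2r+2}(\Gamma_0(N_f)),\qquad r\ge0,$$
be a newform with $N_f\in\{N,Np\}$ and $p\nmid N$. If $N_f=N$, let $\alpha,\beta$ be the roots of $X^2-a_p(f)X+p^{2r+1}$, in either order. If $N_f=Np$, put $\alpha=a_p(f)=\pm p^r$ and $\beta=0$. Set $f_\alpha=f(q)-\beta f(q^p)$ and
$$\sE(f_\alpha)=\begin{cases}(1-p^r/\alpha)(1-\epsilon(p)p^r/\alpha)&\text{if }p\nmid N_f,\\ 1-p^r/\alpha&\text{if }p\mid N_f.\end{cases}$$
We make two assumptions, which enter already in the definitions of the Heegner cycle and of the height pairing.
\begin{itemize}
\item[\textbf{Heeg})] Every prime factor of $N_f$ splits in $K$.
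\item[\textbf{NC})] The form $f_\alpha$ is non-critical (Definition~\ref{def_nc}). This is automatic if $\ord_p(\alpha)<2r+1$.
\end{itemize}

\begin{lthm}\label{thm_main}
Assume \textup{(\textbf{Heeg})} and \textup{(\textbf{NC})}. Let $z_f$ be the Heegner class of \S\ref{ss_heeg}, let $L_p(f_{\alpha/K},s)$ be the $p$-adic $L$-function of \S\ref{ss_Lp}, and let $h_\alpha$ be the $p$-adic height pairing of \S\ref{ss_height}. Then
\begin{equation}\label{eq_main}
\frac{d}{ds}L_p(f_{\alpha/K},s)\Big|_{s=r+1}=\sE(f_\alpha)^2\left(\frac{p^r}{\alpha}\right)^{\nu}\frac{h_\alpha(z_f,z_f)}{u^2|D|^r}.
\end{equation}
\end{lthm}

Theorem~\ref{thm_main} is a specialisation of a formula over the eigencurve, Theorem~\ref{thm_family}.

\begin{remark}
We work with local systems on modular curves. Passing to Kuga--Sato varieties multiplies $z_f$ by $\pm2^r$ and the Poincar\'e pairing by $(-1)^r$, which accounts for the factor $(-4)^{-r}$ in \cite{Nek95,BN}.

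In the exceptional case $\alpha=p^r$, the right side of \eqref{eq_main} is read as $0$, and the formula is elementary. We prove nothing about the higher derivatives in that case. Nor do we treat twists by anticyclotomic characters.
\end{remark}

\subsection{An overview}
\subsubsection{Earlier work}
For $p$ split in $K$ and $f_\alpha$ ordinary, the formula is due to Perrin-Riou \cite{PR} in weight two and to Nekov\'a\v r \cite{Nek95} in higher weight. Disegni \cite{Dis17,Dis22,Dis23} has treated ordinary forms in much greater generality, including non-split primes. For non-ordinary forms and split $p$, Kobayashi \cite{Kob13,Kob14} settled weight two and announced a result in higher weight. From the latter, B\"uy\"ukboduk, Pollack and Sasaki \cite{BPS} deduced a formula at critical slope.

The closest result to ours is the main theorem of B\"uy\"ukboduk and Neamti \cite{BN}, proved with Beilinson--Flach elements. It covers all even weights and slopes $<2r+1$. It assumes that $p$ splits in $K$, that $p\nmid 6h_K$, that $D\neq-3$ is odd, and that the Galois representation of $f$ has big image. It also contains an algebraic factor $\mathscr A/\mathscr B$, shown to be $1$ under a further non-vanishing hypothesis. Theorem~\ref{thm_main} needs none of these hypotheses and has no such factor. As far as we know, no formula was available for non-ordinary forms of weight greater than two when $p$ does not split in $K$.

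\subsubsection{An outline of the proof}
Suppose first that $p\nmid N_f$ and $\ord_p(\alpha)<r-1$. We recover $h_\alpha(z_f,z_f)$ from the pole of $\sum_s h_\alpha(z_f,T_{p^s}z_f)X^s$ at $X=\alpha^{-1}$.
\begin{itemize}
\item The local heights above $p$ do not contribute to this pole (Proposition~\ref{prop_p}). This is the main new step. These heights are integrals of one differential of the third kind, as in Coleman--Gross \cite{CG} and Besser \cite{Bes}; see \cite{BH} for a version with coefficients on Mumford curves. Near the ordinary locus, this differential becomes exact after we apply a polynomial in $U_p$ whose roots have large slope.
\item The other local heights are given by the derivative of an overconvergent family of Rankin--Cohen brackets (\S\ref{sec_kernels}). The computations follow \cite{GZ,PR,Nek95}. We carry them out prime by prime, in the manner of \cite{YZZ}, so as to include even $D$.
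\item This derivative is taken in the weight. It computes the cyclotomic derivative because the two-variable $p$-adic $L$-function vanishes on the central line (Proposition~\ref{prop_R}). This principle goes back to Greenberg--Stevens \cite{GS}. Derivatives of Eisenstein families are used in a related way in \cite{DPV}.
\end{itemize}
Such points are Zariski dense on the eigencurve. The general case follows by interpolation, an idea that we take from \cite{BPS}, using the big Heegner classes of \cite{JLZ}.

\section{Preliminaries}

\subsection{Basic set-up}
\subsubsection{}
Fix embeddings of $\overline\QQ$ into $\CC$ and $\CC_p$, and a sufficiently large finite extension $E$ of $\QQ_p$. We take $\log_p(p)=0$. For $x\in\ZZ_p^\times$ and small $s$, put $\langle x\rangle^s=\exp(s\log_px)$. Let $\fd$ be the different of $K$, and let $r_K(n)$ be the number of integral ideals of norm $n$. The letter $\psi$ runs over $\{1,\epsilon\}$.

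By $O(x)$ we mean a $p$-adically bounded multiple of $x$. For $F,F'\in\CC_p[[X]]$, write $F\sim F'$ if $F-F'$ converges on a disc of radius $>|\alpha|_p^{-1}$. This holds if the $s$-th coefficient of $F-F'$ is $O(p^{js})$ with $j>\ord_p(\alpha)$. If $F$ is meromorphic on such a disc, with at most a simple pole at $\alpha^{-1}$, let $\Res_\alpha F$ be the value of $(1-\alpha X)F$ at $\alpha^{-1}$. It depends only on the class of $F$ under $\sim$.

\subsubsection{}\label{sss_norms}
Let $\ell\mid D$ and $\delta=\ord_\ell(D)$. Let $\epsilon_\ell=(\,\cdot\,,D)_\ell$ be the Hilbert symbol, a character of conductor $\ell^\delta$. Let $\varpi$ be a uniformiser of $K_\ell$, and let $U^i$, $U_K^i$ be the unit filtrations of $\QQ_\ell$, $K_\ell$. By \cite[V, \S3]{Ser}, the norm $\Nm$ satisfies
$$\Nm(U_K^i)=U^i\cap\ker\epsilon_\ell\ \ (i\le\delta),\qquad \Nm^{-1}(U^i)=U^i_K\ \ (i<\delta),\qquad \Nm^{-1}(U^\delta)=U_K^\delta\sqcup(\bar\varpi/\varpi)U_K^\delta.$$

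\subsection{Galois representations and Heegner cycles}\label{ss_heeg}
\subsubsection{}
Let $Y=Y_0(N_f)$. As usual, we tacitly work on a Galois cover given by an auxiliary full level structure, prime to the residue characteristic under consideration. We take invariants in cohomology, pull cycles back from the coarse curve, and divide pairings by the degree of the cover.

Let $\sL=\sL_r$ be the local system whose fibre at an elliptic curve $A$ consists of the homogeneous polynomial maps $T_pA\to E(r)$ of degree $2r$. It has a perfect symmetric $E$-valued pairing, characterised by $[l_1^{2r},l_2^{2r}]=\det(l_1,l_2)^{2r}$ for linear forms $l_1,l_2$. An isogeny $\phi$ induces adjoint maps $\phi^*P=P\circ\phi$ and $\phi_*P=P\circ\hat\phi$.

A \emph{cycle} $a$ is a $G_K$-invariant finite sum of pairs $(y,P)$, with $y\in Y(\overline\QQ)$ and $P\in\sL_y$. Its support is denoted $|a|$. For $m$ prime to $N_f$, put $T_m(A,P)=\sum_C(A/C,\phi_{C*}P)$. Here $C$ runs over the subgroups of order $m$, and $\phi_C:A\to A/C$ is the quotient map. Write $\overline Y=Y_{\overline\QQ}$. The Gysin sequence
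\begin{equation}\label{eq_gysin}
0\to H^1(\overline Y,\sL(1))\to H^1(\overline Y-|a|,\sL(1))\to H^0(|a|,\sL)\to0
\end{equation}
attaches to $a$, Hecke-equivariantly, a class $\AJ(a)\in H^1(K,H^1(\overline Y,\sL(1)))$.

Let $V_f$ be the $f$-isotypic summand of $H^1(\overline Y,\sL(1))$. It has a Poincar\'e pairing $\langle\,,\rangle_f:V_f\times V_f\to E(1)$. By the theorems of Deligne and Carayol it is pure of weight $-1$, so $H^*(K_v,V_f)=0$ for all finite $v\nmid p$.

\subsubsection{}
Suppose that $A$ has complex multiplication by an order of $K$, normalised by the action on the Lie algebra. Using the Weil pairing, put $Q_A(v)=\frac12\langle v,\sqrt D\,v\rangle$. This is a quadratic form of discriminant $D$, whence
\begin{equation}\label{eq_QQ}
[Q_A^r,Q_A^r]=\tbinom{2r}{r}^{-1}|D|^r.
\end{equation}
A $K$-linear isogeny $\phi:A\to A'$ satisfies $\phi_*Q_A=\deg(\phi)Q_{A'}$.

Fix an ideal $\fN$ with $\cO_K/\fN\simeq\ZZ/N_f\ZZ$. For each ideal class $\fa$, equip $A_\fa=\CC/\fa$ with the subgroup $A_\fa[\fN]$, and write $Q_\fa=Q_{A_\fa}$. The \emph{Heegner cycle} is $\Delta=\sum_\fa(A_\fa,Q_\fa^r)$. We let $z_f\in H^1(K,V_f)$ be the $f$-component of $\AJ(\Delta)$.

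On $Y_0(N)$, put $\Delta_n=\sum_\fa\sum_C(A_\fa/C,\phi_{C*}Q_\fa^r)$, where $C$ runs over the subgroups of order $p^n$ that contain no non-zero $\cO_K$-submodule. Dividing an arbitrary subgroup by its largest $\cO_K$-submodule gives
\begin{equation}\label{eq_Deltan}
\sum_{s\ge0}T_{p^s}\Delta_0\,X^s=\prod_\psi(1-\psi(p)p^rX)^{-1}\sum_{n\ge0}\Delta_nX^n.
\end{equation}
If $p\nmid N_f$, then $\Delta_0=\Delta$.

\subsection{$p$-adic $L$-functions}\label{ss_Lp}
Let $D_\alpha\subset D_{\rm cris}(V_f)$ be the line on which $\varphi=\alpha p^{-r-1}$.

\begin{defn}\label{def_nc}
The form $f_\alpha$ is \emph{non-critical} if $D_\alpha\cap\Fil^0=0$, and if specialisation from overconvergent to classical modular symbols is bijective on the generalised eigenspaces of $f_\alpha$.
\end{defn}

Both conditions hold if $\ord_p(\alpha)<2r+1$, by weak admissibility and Stevens' control theorem \cite{PS11}. In slope $2r+1$ they express that $f_\alpha$ is not $\theta$-critical; see \cite{PS13,Bel}.

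Let $\phi_f^\pm$ be the even and odd parts of the modular symbol $\int f(z)P(z,1)\,dz$, viewed as functionals on the Betti realisation of $V_f$. Put $(f,f)=\int_{Y(\CC)}|f|^2y^{2r}dx\,dy$. Riemann's bilinear relation reads
\begin{equation}\label{eq_riemann}
\phi_f^+\wedge\phi_f^-=\pm\tfrac12(2i)^{2r+1}(f,f)\,\langle\,,\rangle_f,
\end{equation}
with a sign that depends at most on the parity of $r$. We may therefore choose periods $\Omega^\pm$, with $\phi_f^\pm/\Omega^\pm$ algebraic, such that
\begin{equation}\label{eq_periods}
\Omega^+\Omega^-=i\,2^{2r+1}D_0^r\,(f,f).
\end{equation}
The $p$-stabilisations of the symbols $\phi_f^\pm/\Omega^\pm$ lift uniquely to overconvergent eigensymbols. Their $\psi$-twisted Mellin transforms $L_p(f_\alpha,\psi,\sigma)$ are analytic functions of a character $\sigma$ of $\ZZ_p^\times$ \cite{MTT,PS11,PS13}. Let $c$ be the conductor of $\psi$ and $\tau(\psi)$ its Gauss sum. For $0\le j\le2r$ and $\pm=(-1)^j\psi(-1)$, we have
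\begin{equation}\label{eq_MTT}
L_p(f_\alpha,\psi,x^j)=\frac{1}{\alpha^{\ord_p(c)}}\Big(1-\frac{\psi(p)p^j}{\alpha}\Big)\Big(1-\frac{\psi(p)\beta}{p^{j+1}}\Big)\frac{c^{j+1}\,j!\,L(f\otimes\psi,j+1)}{(-2\pi i)^{j+1}\tau(\psi)\,\Omega^\pm}.
\end{equation}
Put
$$\mathcal L(f_\alpha,\sigma)=\prod_\psi L_p(f_\alpha,\psi,x^r\sigma),\qquad L_p(f_{\alpha/K},s)=\mathcal L(f_\alpha,\langle x\rangle^{s-r-1}).$$
We write $\mathcal L'(f_\alpha)$ for the left side of \eqref{eq_main}. If $p\nmid N_f$ and $|w|\le r$, then \eqref{eq_MTT} gives $\mathcal L(f_\alpha,x^w)=e_w(f_\alpha)L^{\rm alg}(f,w)$, where
$$e_w(f_\alpha)=\Big(\frac{p^r}{\alpha}\Big)^\nu\prod_\psi\Big(1-\frac{\psi(p)p^{r+w}}{\alpha}\Big)\Big(1-\frac{\psi(p)p^{r-w}}{\alpha}\Big),$$
$$L^{\rm alg}(f,w)=\frac{D^w|D|^{1/2}\,(r+w)!^2\,L(f_{/K},r+1+w)}{2^{2r+1}(2\pi)^{2r+2w+2}\,(f,f)}.$$
Note that $e_0(f_\alpha)=\sE(f_\alpha)^2(p^r/\alpha)^\nu$. By (\textbf{Heeg}) the root number of $f_{/K}$ is $-1$, so $\mathcal L(f_\alpha,1)=0$.

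\subsection{Frobenius on de Rham cohomology}
We use Hyodo--Kato theory in the following form.

\begin{theorem}[Beilinson, Colmez--Nizio\l, Shao]\label{thm_HK}
Let $F/\QQ_p$ be finite, with residue field of order $p^d$, and let $\sigma_F\in G_F$ lift its Frobenius. Let $Z'\to Z$ be a morphism of smooth $F$-varieties, or of quasi-compact smooth dagger spaces over $F$. Then $H^*_\dR(Z,Z')\otimes_F\CC_p$ has a linear automorphism $\Phi$ with the following properties.
\begin{itemize}
\item[i)] It commutes with the long exact sequence of the pair, and with pull-back along morphisms of pairs. This includes morphisms from a dagger pair to an algebraic pair.
\item[ii)] The $p$-adic \'etale cohomology of an algebraic pair is potentially semistable. The filtered comparison isomorphism identifies $\Phi$ with $\sigma_F^{-1}\varphi^d$ acting on $D_{\rm pst}$.
\item[iii)] Suppose that $Z$ is the generic fibre of the complement of a relative normal crossings divisor in a smooth proper $\cO_F$-scheme. Then $\Phi$ acts on $H^*_\dR(Z)$ as the $p^d$-power Frobenius on the rigid cohomology of the special fibre.
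\end{itemize}
\end{theorem}

Indeed, $\Phi$ is $\sigma_F^{-1}\varphi^d$ on the fibre of $\mathbf R\Gamma_{\rm HK}(Z)\to\mathbf R\Gamma_{\rm HK}(Z')$, transported by the Hyodo--Kato isomorphism attached to $\log_p$. For algebraic varieties, the functorial complexes and (ii), (iii) are in \cite{Bei}; see also \cite{DN}. For rigid and dagger spaces, the functorial complexes and isomorphisms are in \cite[Theorem 1.3 and \S4]{CN}. The natural map from the algebraic to the analytic theory respects Frobenius, the Galois action and the Hyodo--Kato isomorphism by \cite[Theorem 5.2]{Sha}.

We apply the theorem to cohomology with coefficients in $\sL$. This is cut out, by an idempotent of $\QQ[\{\pm1\}^{2r}\rtimes S_{2r}]$, from the cohomology of the $2r$-th power of the universal elliptic curve.

\section{Height pairings}

\subsection{Definition}\label{ss_height}
We recall Nekov\'a\v r's construction by mixed extensions \cite{Nek93}, in a form that applies in families.

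\subsubsection{}\label{sss_height}
Let $R$ be a reduced affinoid $E$-algebra, and let $S$ be a finite set of primes containing $p$. Let $V$ be a $G_{\QQ,S}$-representation, free of rank two over $R$, with a perfect alternating pairing to $R(1)$. Write $\bD(-)$ for the $(\varphi,\Gamma)$-module over the relative Robba ring $\mathcal R$. Suppose that we are given a triangulation $0\to\bD^+\to\bD(V)\to\bD^-\to0$ at $p$, and that at every point $y$ of ${\rm Spm}\,R$,
\begin{equation}\label{eq_acyclic}
H^*(K_v,V_y)=0\quad(v\in S,\ v\nmid p),\qquad H^0(K_v,\bD_y^\pm)=H^2(K_v,\bD_y^\pm)=0\quad(v\mid p).
\end{equation}
These groups are computed by perfect complexes that commute with base change \cite{KPX}. Hence \eqref{eq_acyclic} is an open condition. Under it, $H^1(K_v,\bD^-)$ is projective and commutes with base change. Put
$$\Sel(V)=\ker\Big(H^1(G_{K,S},V)\to\bigoplus_{v\mid p}H^1(K_v,\bD^-)\Big).$$

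Let $a,b\in\Sel(V)$, and let $M_a,M_b$ be the corresponding extensions of $R$ by $V$. The cup product $a\cup b\in H^2(G_{K,S},R(1))$ vanishes, since it vanishes locally. So there is a \emph{mixed extension} $M$, with graded pieces $R(1),V,R$, having $M_a$ as a quotient and $M_b^*(1)$ as a subobject. It yields classes $\kappa_v\in H^1(K_v,R(1))$ as follows.

If $v\nmid p$, then $M|_{G_{K_v}}$ is canonically the sum of $V$ and an extension $\kappa_v$ of $R$ by $R(1)$. If $v\mid p$, then $\bD(M_a)$ is induced from a unique subextension $\bD_a^+$ of $\mathcal R$ by $\bD^+$. Dually, $\bD^+$ lifts uniquely to $\bD(M_b^*(1))$. The inverse image of $\bD_a^+$ in $\bD(M)$, modulo this lift, is an extension $\kappa_v$ of $\mathcal R$ by $\mathcal R(1)$.

Put $\lambda_v=-\log_p(\Nm v)\ord_v$ for $v\nmid p$, and $\lambda_v=\log_p\circ\Nm_{K_v/\QQ_p}$ for $v\mid p$. Using Kummer theory, define
$$h(a,b)=\sum_v\lambda_v(\kappa_v)\in R.$$
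Another choice of $M$ changes $(\kappa_v)$ by a global class, so it does not change the sum. The pairing $h$ is bilinear, depends linearly on the pairing on $V$, and commutes with base change. We fix the universal sign in the duality conventions so that, for divisors on a curve, the local term attached to $({\rm div}\,g,b)$ is $\lambda_v(g(b))$.

\subsubsection{}
For $V=V_f$, let $\bD^+=\bD^+_\alpha$ be the saturated submodule with $D_{\rm cris}(\bD^+)=D_\alpha$. The Frobenius eigenvalues of $\bD^+$ and $\bD^-$ are $\alpha p^{-r-1}$ and $p^r/\alpha$. Hence \eqref{eq_acyclic} holds unless $\alpha=p^r$; recall that $K_v=\QQ_p$ if $p\mid N_f$. Under (\textbf{NC}), the group $\Sel(V_f)$ is then the Bloch--Kato Selmer group, and we write $h_\alpha$ for $h$.

This is Nekov\'a\v r's pairing for the splitting of the Hodge filtration given by $D_\alpha$. For its comparison with the pairing defined by Selmer complexes, which is the one used in \cite{BN}, see \cite[Theorem III]{Ben}.

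\subsection{Local heights away from $p$}
For the rest of this section, assume that $p\nmid N_f$ and $r\ge1$. Let $a$ be a cycle with $\AJ(a)\in H^1(K,V_f)$. Using \eqref{eq_gysin}, we realise $M_a$ inside $H^1(\overline Y-|a|,\sL(1))$. For a cycle $b$ disjoint from $a$, take the inverse image of $M_a$ in $H^1(\overline Y-|a|,|b|;\sL(1))$, and push it out along
$$[\,\cdot\,,b]:H^0(|b|,\sL(1))\to E(1).$$
The result is a mixed extension $M$ for $\AJ(a)$ and the $f$-component of $\AJ(b)$. These classes lie in $\Sel(V_f)$: they are de Rham by Theorem~\ref{thm_HK}, and $H^1_g=H^1_f$ for $V_f$. We put $h_v(a,b)=\lambda_v(\kappa_v)$.

Let $v\nmid p$, and suppose that the points of $a$ and $b$ reduce into the smooth locus $\mathcal Y$ of the integral model of $Y$. This holds for the cycles $T_m\Delta$: if $v\mid\ell\mid N$, their points are ordinary, and the $\ell$-part of the level subgroup is \'etale or multiplicative. Put
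$$(a\cdot b)_v=\sum(y\cdot y')_v\,[P,P'].$$
The sum runs over the terms $(y,P)$ of $a$ and $(y',P')$ of $b$ with the same reduction. The multiplicity is measured by $\ord_v$, and $[P,P']$ is computed at the common reduction. The following lemma is due to Brylinski \cite{Bry} and Nekov\'a\v r \cite[II.2]{Nek95}.

\begin{lemma}\label{lem_away}
We have $h_v(a,b)=-(a\cdot b)_v\log_p\Nm v$.
\end{lemma}

\begin{proof}
The $G_{K_v}$-invariant lift of $1$ to $M_a$ is a class $g\in H^1(Y_{K_v}-|a|,\sL(1))$ with residue $a$, and $\kappa_v=[g|_{|b|},b]$. Extend the base so that all points are rational. Every component of the special fibre of $\mathcal Y$ dominates the $j$-line. By Igusa's monodromy theorem, $\sL$ has no non-zero section over an open subset of it. By purity, $g$ therefore extends to the complement in $\mathcal Y$ of the closure of $|a|$.

On the strict henselisation at a closed point, Kummer theory gives $g=\sum P\otimes t_y$. Here $(y,P)$ runs over the terms of $a$ through that point, and $t_y$ is a local equation of $y$. Evaluating on $b$ gives $\ord_v(\kappa_v)=(a\cdot b)_v$.
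\end{proof}

\subsection{Local heights above $p$}

\begin{proposition}\label{prop_p}
Assume that $\ord_p(\alpha)<r$. Let $a$ be a cycle with $\AJ(a)\in H^1(K,V_f)$, supported on curves with complex multiplication by non-maximal orders of $K$ of conductor prime to $p$. Then, for each $v\mid p$,
$$\sum_{s\ge0}h_v(a,T_{p^s}\Delta)X^s\sim0.$$
\end{proposition}

\begin{proof}
\emph{Step 1: a differential of the third kind.}
Let $(\sH,\nabla)$ be the de Rham realisation of $\sL$, canonically extended to $X_0(N)$. Its Hodge filtration has graded pieces ${\rm gr}^i\sH=\underline\omega^{2i}$ for $|i|\le r$. Since $\Fil^0D_\dR(\bD^+)=0$, there is a unique lift of $1$ in
$$\Fil^0D_\dR(\bD_a^+)\subset\Fil^0H^1_\dR(Y-|a|,\sH(1)).$$
We have $H^1(X_0(N),\Fil^1\sH)=0$ for degree reasons. So this class is represented by a global section $\eta$ of $\Fil^0\sH\otimes\Omega^1$ with logarithmic poles at $|a|$ and the cusps.

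Fix an embedding $K_v\subset\CC_p$, and a finite extension $F$ of $K_v$ over which the points of $|a|$ are rational. Let $\Phi$ and $d$ be as in Theorem~\ref{thm_HK}. The class of $\eta$ is killed by $\Pi(\Phi)$, where
$$\Pi(Z)=(Z-1)\big(Z-(\alpha p^{-r-1})^d\big).$$

Let $\cW$ be $Y-|a|$, or a dagger affinoid in it on which $\sH$ has no non-zero horizontal section. Let $b$ be a cycle in $\cW$, and let $\xi$ be an $\sH$-valued differential on $\cW$ whose class is killed by $\Pi(\Phi)$. Then $\xi$ defines a class $(\xi,0)\in H^1_\dR(\cW,|b|;\sH(1))$, and $\Pi(\Phi)(\xi,0)$ lies in the subspace $H^0(|b|,\sH(1))$. Put
$$I(\xi,b)=\Pi(p^{-d})^{-1}\,[\Pi(\Phi)(\xi,0),b].$$
By Theorem~\ref{thm_HK}(i), this is bilinear and does not change when $\cW$ is shrunk. As $b$ is Galois invariant, $[\,\cdot\,,b]$ kills $\Fil^1\sH$ and carries $\Phi$ to $p^{-d}$. In particular, $I(\nabla g,b)=\pm[g,b]$.

The image of $(\eta,0)$ is the lift of $1$ in $\Fil^0D_\dR(\kappa_v)$, and $I(\eta,b)$ is its component in the eigenspace $\Phi=p^{-d}$. For a Kummer extension, this component is $\pm\log_p(\kappa_v)$. Hence $h_v(a,b)$ is, up to a universal sign, the sum of the $I(\eta,b)$ over the embeddings of $K_v$. By \eqref{eq_Deltan}, it suffices to prove that $\sum_nI(\eta,\Delta_n)X^n\sim0$.

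\emph{Step 2: the operator $U$.}
For small rational $c\ge0$, let $\cX_c\subset X_0(N)$ be the locus where the Hasse invariant has valuation $\le c$. Let $\cW_c$ be the dagger affinoid obtained by removing the residue discs of the cusps and of the ordinary points of $|a|$. For small $c$ it does not meet $|a|$. It carries no non-zero horizontal section of $\sH$, since such a section would give a non-zero $p$-adic modular form of weight $-2r$ with constant $q$-expansions.

On sections of $\sH$ and of $\sH\otimes\Omega^1$, define $U=\sum_C\phi_C^*$, the sum running over the non-canonical subgroups of order $p$. This operator commutes with $\nabla$ and preserves the filtration. If $p$ does not split, then $|a|$ is supersingular. If $p$ splits, then $|a|$ is a $G_{\QQ_p}$-stable set of canonical lifts, and so it is stable under division by the canonical subgroup. In both cases $U$ acts on sections over $\cW_c$, and it preserves the differentials on $\cX_c$ with logarithmic poles at $|a|$ and the cusps.

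The canonical subgroup of $A_\fa$, if it exists, is $\cO_K$-stable. So $\Delta_1$ consists of quotients by non-canonical subgroups. By the Katz--Lubin theorem \cite[Theorem 3.3]{Buz}, such a quotient $A/C$ has canonical subgroup $A[p]/C$, and each further non-canonical quotient divides the valuation of the Hasse invariant by $p$. Thus, for $n\ge1$, the cycle $\Delta_{n+1}$ is the image of $\Delta_n$ under the adjoint of $U$. Moreover, for fixed $c>0$, we have $|\Delta_n|\subset\cW_c$ for all large $n$. In the split case this uses that the reductions of the points of $\Delta_n$ have endomorphism ring $\cO_K$, while those of $|a|$ do not.

The map $U:H^1_\dR(\cW_c,|\Delta_{n+1}|;\sH(1))\to H^1_\dR(\cW_c,|\Delta_n|;\sH(1))$ commutes with $\Phi$. Indeed, pull-back to a finite \'etale cover of $\cW_c$ over which all the $C$ are defined is injective, and it turns $U$ into a sum of pull-backs. Hence
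\begin{equation}\label{eq_adjoint}
I(U\xi,\Delta_n)=I(\xi,\Delta_{n+1})\qquad(n\gg0).
\end{equation}

\emph{Step 3: exactness.}
The group $H^1_\dR(\cW_0,\sH)$ is the rigid cohomology of the reduction of $\cW_0$. Its untwisted Frobenius ${\rm Fr}$ is the pull-back along division by the canonical subgroup, and $U\circ{\rm Fr}=p^{2r+1}$; see \cite{Col96}.

Restriction from $Y-|a|$ to $\cW_0$ carries $p^{(r+1)d}\Phi$ to ${\rm Fr}^d$. To see this, note that $H^1_\dR(Y-|a|,\sH)$ is spanned by the images of the groups $H^1_\dR(Y-y,\sH)$ with $y\in|a|$. Each $y$ extends to a section of the smooth model of $Y$. So Theorem~\ref{thm_HK}(iii) applies to the Kuga--Sato variety over $Y-y$.

It follows that the class of $\eta$ on $\cW_0$ is killed by $P(U)$, where
$$P(Z)=(Z^d-p^{rd})(Z^d-\beta^d)=\textstyle\sum_iP_iZ^i.$$
The cohomology of $\cW_0$ is computed by the overconvergent logarithmic de Rham complex of the affinoid $\cX_0$ \cite{BC}. Therefore $P(U)\eta=\nabla g$ for a section $g$ of $\sH$ over some $\cX_c$ with $c>0$. By \eqref{eq_adjoint}, there is an $n_0$ such that
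\begin{equation}\label{eq_recursion}
\sum_iP_i\,I(\eta,\Delta_{n_0+n+i})=\pm[g,\Delta_{n_0+n}]=\pm[U^ng,\Delta_{n_0}]\qquad(n\ge0).
\end{equation}

\emph{Step 4: decay.}
Let $g_0$ be the image of $g$ in ${\rm gr}^{-r}\sH$, an overconvergent form of weight $-2r$. On ${\rm gr}^{-r}\sH$ the operator $U$ is $p^{2r+1}U_p$, where $U_p$ has its usual effect on $q$-expansions. We have $\nabla U^ng\in\Fil^0\sH\otimes\Omega^1$, and the Kodaira--Spencer maps ${\rm gr}^i\sH\to{\rm gr}^{i-1}\sH\otimes\Omega^1(\log{\rm cusps})$ are isomorphisms for $i>-r$. So $U^ng$ modulo $\Fil^1\sH$ is obtained from $p^{(2r+1)n}U_p^ng_0$ by a fixed differential operator. Hence
$$[U^ng,\Delta_{n_0}]=p^{(2r+1)n}\,\vartheta(U_p^ng_0)$$
for a continuous functional $\vartheta$ on the Banach space $H^0(\cX_c,\underline\omega^{-2r})$.

On this space $U_p$ is compact with integral eigenvalues, so $\sum_nU_p^nX^n$ converges for $|X|_p<1$. By \eqref{eq_recursion}, the series
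$$(1-p^{rd}X^d)(1-\beta^dX^d)\sum_nI(\eta,\Delta_n)X^n$$
converges for $|X|_p<p^{2r+1}$. Since $\ord_p(\beta)>r$, the series $\sum_nI(\eta,\Delta_n)X^n$ converges for $|X|_p<p^r$. As $|\alpha|_p^{-1}<p^r$, this proves the proposition.
\end{proof}

\section{The analytic and geometric kernels}\label{sec_kernels}
In this section $N_f=N$.

\subsection{Coefficients}
Let $n,n'$ be positive integers with $D\mid nN+n'$. For a prime $\ell$, put $k=\ord_\ell(n)$ and $\chi_\ell=(-nn'N,D)_\ell$, and define
$$s_\ell(w)=\begin{cases}\sum_{i=0}^k\epsilon(\ell)^i\ell^{2w(k-i)}&\text{if }\ell\nmid D,\\ \ell^{2wk}+\chi_\ell&\text{if }\ell\mid D,\ k>0,\\ 1&\text{if }\ell\mid D,\ k=0,\end{cases}\qquad S_w(n,n')=r_K(n')\prod_\ell s_\ell(w).$$
Let $\dot s_\ell$ and $\dot S(n,n')$ be the formal derivatives at $w=0$, where the derivative of $\ell^w$ is $\log_p\ell$. In particular $\dot s_p=0$.

\begin{lemma}\label{lem_sign}
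If $\ell\mid D$ and $\ell\nmid n$, then $\chi_\ell=1$. We have $S_0(n,n')=0$. Moreover, $\dot S(n,n')=0$ unless there is exactly one prime $\ell$ with $\chi_\ell=-1$, in which case $\dot S(n,n')=r_K(n')\,\dot s_\ell\prod_{\ell'\ne\ell}s_{\ell'}(0)$.
\end{lemma}

\begin{proof}
In the first situation, $-n'/nN\in1+D\ZZ_\ell$ is a norm. It follows that $\chi_\ell=-1$ forces $s_\ell(0)=0$ if $\ell\mid D$. If $\ell\nmid D$, it forces $\ell$ to be inert and $\ord_\ell(nn')$ to be odd, so that $r_K(n')s_\ell(0)=0$. By the product formula, the number of primes with $\chi_\ell=-1$ is odd. The lemma follows.
\end{proof}

Put $P_{j,w}(x,y)=\sum_i(-1)^i\binom{j+2w}{j-i}\binom jix^iy^{j-i}$. The $j$-th Rankin--Cohen bracket of forms of weights $2w+1$ and $1$ is given by $[q^x,q^y]_j=P_{j,w}(x,y)q^{x+y}$. Define
$$b_{j,w}(m)=\sum_{\substack{nN+n'=m|D|\\ n,n'>0}}S_w(n,n')P_{j,w}(nN,n'),\qquad \dot b(m)=\sum_{\substack{nN+n'=m|D|\\ n,n'>0}}\dot S(n,n')P_{r,0}(nN,n').$$
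Let $c_{j,w}(m)$ and $\dot c(m)$ be the subsums over $p\nmid nn'$.

\begin{lemma}\label{lem_euler}
Let $j+w=r$, with $w\ge0$ and $j>\ord_p(\alpha)$, and let $p\nmid m$. Then
$$\sum_sb_{j,w}(mp^s)X^s\sim Z_w(X)\sum_sc_{j,w}(mp^s)X^s,\qquad Z_w(X)=\frac{1-p^{2r}X^2}{\prod_\psi(1-\psi(p)p^{r-w}X)(1-\psi(p)p^{r+w}X)}.$$
The same relation holds between $\dot b$ and $\dot c$, with the factor $Z_0$.
\end{lemma}

\begin{proof}
The terms of $b_{j,w}(mp^s)$ with $p^s\mid n$ contribute $O(p^{js})$. In any other term, $(n,n')=p^i(n_0,n_0')$ with $i<s$, where $(n_0,n_0')$ indexes a term of $c_{j,w}(mp^{s-i})$. Scaling does not change the $\chi_\ell$, and $\chi_p=1$ if $p\mid D$. So it multiplies the term by $\gamma_ip^{ij}$, where $\gamma_0=1$ and, for $i>0$,
$$\gamma_i=r_K(p^i)\sum_{k=0}^i\epsilon(p)^kp^{2w(i-k)}\quad(p\nmid D),\qquad\gamma_i=p^{2wi}+1\quad(p\mid D).$$
In both cases $\sum_i\gamma_i(p^jX)^i=Z_w(X)$. The same argument applies to $\dot b$, because $\dot s_p=0$.
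\end{proof}

\subsection{The analytic kernel}

\begin{proposition}\label{prop_analytic}
\leavevmode
\begin{itemize}
\item[i)] Let $j,w\ge1$ and $j+w=r$. There is a form $\Theta\in S_{2r+2}(\Gamma_0(N))$ with rational coefficients $a_m(\Theta)=b_{j,w}(m)+O(m^j)$, such that
$$(\Theta,f)/(f,f)=-\tbinom{2r}{j}|D|^rL^{\rm alg}(f,w).$$
\item[ii)] Let $j\ge1$ and $w_0\ge0$. For $t$ in a small disc, define $c_{j,w_0+t}(m)$ by reading $\ell^{w_0+t}$ as $\ell^{w_0}\langle\ell\rangle^t$. Then $\sum_mc_{j,w_0+t}(m)q^m$ is an analytic family of overconvergent forms of tame level $\Gamma_0(N)$ and weight $2(j+w_0+t)+2$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Fix an ideal $\fa$ and put $Q(x)=\Nm x/\Nm\fa$. For $\mu\in\fd^{-1}\fa/\fa$, let $\theta_\mu=\sum_{x\in\mu+\fa}q^{Q(x)}$. Consider also the lattice $\fa'=\fa\fN$ with the form $Q'=Q/N$. Inclusion identifies the two discriminant groups. Conjugation by ${\rm diag}(N,1)$ then identifies the Weil representation of $\Gamma_0(N)$ for $\fa$ with that of $\Gamma^0(N)$ for $\fa'$. In particular, if $\gamma\in\Gamma_0(N)$ has bottom row $(Nc,d)$, then $\theta_0|_1\gamma=\sum_\mu\rho_\mu(c,d)\theta_\mu$. Here $\rho_\mu$ is a matrix coefficient for $\fa'$. It depends only on $(c,d)$ modulo $D$, and for $c>0$ it equals
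$$\rho_\mu(c,d)=\frac{-i}{c\,|D|^{1/2}}\sum_{y\in(\mu+\fa')/c\fa'}e^{2\pi i\,dQ'(y)/c}.$$
Put
$$G_\mu(z)=\frac12\sum_{(c,d)=1}\frac{\rho_\mu(c,d)}{(cz+d)^{2w+1}},\qquad G(z)=\frac12\sum_{(c,d)=1,\ D\mid c}\frac{\epsilon(d)}{(cz+d)^{2w+1}}.$$
We have $G_\mu=\sum_\gamma\rho_\mu(\gamma)\,G|\gamma$, summed over $\Gamma_0(|D|)\backslash{\rm SL}_2(\ZZ)$. So $\sum_\mu[G_\mu(Nz),\theta_\mu]_j$ is the trace of $[G(Nz),\theta_0]_j$ from level $N|D|$ to level $N$. Define
$$\Theta=\frac{|D|^jL(2w+1,\epsilon)}{2u\,C}\sum_\fa\sum_\mu[G_\mu(Nz),\theta_\mu]_j,\qquad C=\frac{(-1)^{w+1}(2\pi)^{2w+1}}{(2w)!\,|D|^{2w+1/2}}.$$

As in \cite[IV.1]{GZ}, we may replace $L(2w+1,\epsilon)G(Nz)$ by $L^{(N)}(2w+1,\epsilon)$ times the Eisenstein series of the cusp $\infty$ of $\Gamma_0(N|D|)$. Indeed, by M\"obius inversion, the difference contributes forms of level properly dividing $N$, and these are orthogonal to $f$. Unfolding \cite[\S5]{Zag} now gives
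$$(\Theta,f)=\frac{|D|^j}{C}\binom{j+2w}{j}\frac{(2r)!}{(4\pi)^{2r+1}}L(f_{/K},r+1+w),$$
which is the stated formula.

We turn to the coefficients. By Lipschitz's formula, as in \cite{BK}, the coefficient of $q^{n/|D|}$ in $G_\mu$ vanishes unless $n/|D|\equiv-Q'(\mu)\bmod\ZZ$. In that case, for $n>0$, it equals
$$C\,n^{2w}\prod_\ell W_\ell,\qquad W_\ell=(1-\ell^{-2w})\sum_{i\ge0}d_i\,\ell^{-2wi}.$$
Here $\ell^{-i}d_i$ is the proportion of $y\in\mu+\fa'_\ell$ with $Q'(y)\equiv-n/|D|\bmod\ell^i$.

Suppose that $\mu$ contains an element $x\ne0$ with $Q(x)=n'/|D|$. The congruence then says that $D\mid nN+n'$. We claim that
$$W_\ell=(1-\epsilon(\ell)\ell^{-2w-1})\,\ell^{-2w\ord_\ell(n)}s_\ell(w).$$
For $\ell\nmid D$, this is the classical local density of a unimodular binary form. For $\ell\mid D$, we use \S\ref{sss_norms}. It shows that $Q'$ maps the Haar probability measure on $x+\fa_\ell$ to a measure on $Q'(x)+\ZZ_\ell$ with density $1$ if $\ell\nmid n$, and with density $1+\epsilon_\ell(\,\cdot\,/Q'(x))$ if $\ell\mid n$. In the first case all the $d_i$ are $1$. In the second, $d_i=1$ for $i<\ord_\ell(n)$, and $d_i=1+\chi_\ell$ for $i\ge\ord_\ell(n)$. This proves the claim.

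There are $2u\,r_K(n')$ pairs $(\fa,x)$ with $Q(x)=n'/|D|$. So the terms with $nn'\ne0$ contribute $b_{j,w}(m)$ to $a_m(\Theta)$. The same computation shows that $C^{-1}L(2w+1,\epsilon)G_0$ has rational coefficients with bounded denominators. As $P_{j,w}$ is homogeneous of degree $j$, the terms with $nn'=0$ contribute $O(m^j)$.

(ii) We have $\rho_\mu(ec,ed)=\epsilon(e)\rho_\mu(c,d)$ for $e$ prime to $D$. So multiplication by $L(2w+1,\epsilon)$ turns $G_\mu$ into a sum over all non-zero $(c,d)$, with coefficients periodic modulo $D$. Thus
$$C^{-1}L(2w+1,\epsilon)\,G_\mu(|D|z)={\rm const}+\sum_{c,e\ge1}\hat\rho_\mu(c,e)\,e^{2w}q^{ce},$$
where $\hat\rho_\mu$ is an odd $\overline\QQ$-valued function modulo $D$ that does not depend on $w$. Remove the terms with $p\mid ce$, and put $w=w_0+t$. The result is a linear combination of twists of $p$-depleted Eisenstein families, so it is an overconvergent family \cite{Col97}. Deplete $\theta_\mu(|D|z)$ in the same way. Our series is obtained by applying $U_{|D|}$ to a linear combination of brackets of these forms.

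Brackets preserve overconvergent families. To see this, let $\mathbb E$ be the normalised Eisenstein series of level one and weight $4(p-1)$. Over a small disc, a family has the form $\mathbb E^\tau g$, with $g$ of fixed weight. The expression $\mathbb E^{-\tau}[\mathbb E^\tau g,g']_j$ is a polynomial in $\tau$ of degree $\le j$, and for integers $\tau\ge0$ it is an algebraic bidifferential operator in $g,g'$.

It remains to check the tame level. By density, we may assume that $w$ is a positive integer. The vectors $(G_\mu(Nz))$ and $(\theta_\mu)$ transform under dual representations of $\Gamma_0(N)$, which factor through ${\rm SL}_2(\ZZ/D\ZZ)$. If $p\nmid D$, depletion is a combination of translations by multiples of $|D|/p$, and it preserves these transformation laws on $\Gamma_0(Np^2)$. If $p\mid D$, depletion selects the $\mu$ with $p\nmid|D|Q(\mu)$. This projection commutes with $\Gamma_0(Np^\nu)$, which acts on the $p$-part of $\mu$ through multiplication by units, up to scalars. So the series is a modular form on $\Gamma_0(Np^{\nu+2})$.
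\end{proof}

\subsection{The geometric kernel}

\begin{proposition}\label{prop_geometric}
For $m$ prime to $N$ with $r_K(m)=0$, we have
$$\sum_{v\nmid p}(T_m\Delta\cdot\Delta)_v\log_p\Nm v=u^2\tbinom{2r}{r}^{-1}\,\dot b(m)+O(m^r).$$
\end{proposition}

\begin{proof}
Let $v\mid\ell\neq p$. If $\ell$ splits, all isogenies between the reductions $\bar A_\fa$ are given by ideals. None has degree $m$, so $v$ does not contribute.

Suppose that $\ell$ does not split. Let $\cO_B$ be the endomorphism ring of the reduction of $(A_{\cO_K},A_{\cO_K}[\fN])$. It is an Eichler order in the quaternion algebra $B=K\oplus K^\perp$ ramified at $\ell$ and $\infty$. The homomorphisms $\bar A_\fb\to\bar A_\fa$ that respect the level structures form the lattice $\fa\cO_B\fb^{-1}$. The order $\cO_{B,\ell}$ is maximal. For $\ell'\ne\ell$, the action on the Tate module identifies $\cO_{B,\ell'}$ with the set of maps
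\begin{equation}\label{eq_order}
x\mapsto\xi x+\zeta\bar x,\qquad\zeta\in(\fd^{-1}\bar\fN)_{\ell'},\quad\xi+\zeta\in\cO_{K,\ell'}.
\end{equation}
By the moduli interpretation of $T_m$ (see \cite[III.4]{GZ} and \cite{Con}),
$$(T_m\Delta\cdot\Delta)_v=\frac12\sum_{\fa,\fb}\ \sum_{\deg\phi=m}\mu(\phi)\,[\phi_*Q_\fb^r,Q_\fa^r].$$
Here $\mu(\phi)$ is the largest $i$ such that $\phi$ lifts modulo $\varpi^i$, for a uniformiser $\varpi$ of $K_v$.

Write $\phi=\phi^++\phi^-$, with $\phi^+$ linear and $\phi^-$ antilinear over $K$. Put $n'=|D|\deg\phi^+$ and $nN=|D|\deg\phi^-$. By the local descriptions of $\cO_B$, both $n$ and $n'$ are integers. We have $nN+n'=m|D|$, and $n>0$ because $r_K(m)=0$. Expand $\phi_*Q_\fb^r$ in eigencoordinates for the action of $K$. The coefficient of $Q_\fa^r$ is $P_{r,0}(\deg\phi^-,\deg\phi^+)$, and the other monomials are orthogonal to $Q_\fa^r$. By \eqref{eq_QQ},
$$[\phi_*Q_\fb^r,Q_\fa^r]=\tbinom{2r}{r}^{-1}P_{r,0}(nN,n').$$
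The terms with $n'=0$ therefore contribute $O(m^r)$.

By Gross's theorem \cite{Gro}, the endomorphism ring of the formal group modulo $\varpi^i$ is $\cO_{K_v}+\varpi^{i-1}\cO_{B,\ell}$. Write $\cO_{B,\ell}=\cO_{K_v}\oplus\cO_{K_v}\phi_0$. Its reduced discriminant $D\Nrd(\phi_0^-)$ has valuation $1$. Hence $\mu(\phi)=(\ord_\ell(n)+1)/2$ if $\ell$ is inert, and $\mu(\phi)=\ord_\ell(n)$ if $\ell$ is ramified.

We now count the triples $(\fa,\fb,\phi)$ with given $n,n'>0$. An element $\gamma\in B$ with $\Nrd\gamma^-/\Nrd\gamma^+=nN/n'$ exists if and only if $\ell$ is the only prime with $\chi_\ell=-1$. Suppose that this holds. By Hilbert's Theorem 90, these elements form one orbit under $K^\times\times K^\times$, with stabiliser $\QQ^\times$. Fix one of them, $\gamma$. The number of triples is then $2u^2\prod_{\ell'}O_{\ell'}$. Here $O_{\ell'}$ counts the pairs $(\fa,\fb)$ of fractional ideals of $K\otimes\QQ_{\ell'}$, modulo $\QQ_{\ell'}^\times$, such that
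$$\gamma\in\fa\,\cO_{B,\ell'}\fb^{-1},\qquad\ord_{\ell'}(\Nrd(\gamma)\,\Nm\fb/\Nm\fa)=\ord_{\ell'}(m).$$
\begin{itemize}
\item If $\ell'$ splits, \eqref{eq_order} gives $O_{\ell'}=(\ord_{\ell'}(n')+1)(\ord_{\ell'}(n)+1)$.
\item If $\ell'$ is inert, then $O_{\ell'}$ is $1$ or $0$ according as $\ord_{\ell'}(n')$ is even or odd. In the first case, $\ord_{\ell'}(n)$ is odd exactly when $\ell'=\ell$.
\item If $\ell'$ ramifies, two pairs satisfy the norm condition. For $\ell'=\ell$, both count. For $\ell'\ne\ell$, they differ by multiplying $\zeta$ by $\bar\varpi'/\varpi'$, where $\varpi'$ is a uniformiser of $K_{\ell'}$. Put $i=\ord_{\ell'}(D/n)$. The condition \eqref{eq_order} is automatic if $i\le0$. Otherwise it reads $-\xi/\zeta\in U_K^i$, and we know that $\Nm(-\xi/\zeta)=-n'/nN\in U^i$. By \S\ref{sss_norms}, $O_{\ell'}=2$ if $\ell'\mid n$, and $O_{\ell'}=1$ if not.
\end{itemize}
Altogether,
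$$\mu(\phi)\log_p(\Nm v)\prod_{\ell'}O_{\ell'}=r_K(n')\,\dot s_\ell\prod_{\ell'\ne\ell}s_{\ell'}(0).$$
The proposition follows from Lemma~\ref{lem_sign}, since $\dot s_p=0$.
\end{proof}

\section{Big Heegner classes}
The class $\sZ$ below is the restriction to the central line of the class of \cite{JLZ}; see also \cite{BL}. We recall its construction, because we need the duality and the $p$-adic $L$-function to be normalised by the same constant.

\begin{proposition}\label{prop_family}
Assume \textup{(\textbf{Heeg})}, \textup{(\textbf{NC})} and $\alpha\ne p^r$. There exist:
\begin{itemize}
\item a smooth connected affinoid curve $\fX={\rm Spm}\,R$, finite over a small disc with coordinate $t$, and a point $y_0$ above $t=0$;
\item a Zariski dense set $\fX^{\rm cl}\ni y_0$, and for each $y\in\fX^{\rm cl}$ a newform $f_y$ of weight $2r_y+2$, where $r_y=r+t(y)$, together with a choice of $\alpha_y$;
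\item data $(\bV,\bD^+,\langle\,,\rangle)$ over $R$ as in \S\ref{sss_height}, a class $\sZ\in\Sel(\bV)$, a unit $\mathbf a\in R^\times$, and an analytic function $\fL(y,\sigma)$.
\end{itemize}
They have the following properties.
\begin{itemize}
\item[i)] We have $(f_{y_0},\alpha_{y_0})=(f,\alpha)$. For $y\ne y_0$, the form $f_y$ has level $N$, and $\ord_p(\alpha_y)=\ord_p(\alpha)<r_y-1$. The eigenvalues $a_\ell(f_y)$, for $\ell\nmid Np$, are interpolated by elements of $R$, and $\mathbf a(y)=\alpha_y$.
\item[ii)] For each $y\in\fX^{\rm cl}$, there are an isomorphism $\bV_y\simeq V_{f_y}$ and a scalar $\Omega_y\ne0$ such that
$$\bD^+_y=\bD^+_{\alpha_y},\qquad\sZ_y=\sE(f_{y,\alpha_y})\,z_{f_y},\qquad\langle\,,\rangle_y=\Omega_y\langle\,,\rangle_{f_y},\qquad\fL(y,\sigma)=\Omega_y\,\mathcal L(f_{y,\alpha_y},\sigma).$$
\item[iii)] If $\alpha\ne\beta$, then $\fX$ is the disc itself.
\end{itemize}
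\end{proposition}

\begin{proof}
\emph{The family.} Let $\Lambda$ be the ring of functions bounded by $1$ on a small open $t$-disc, and put $x^\br=x^r\langle x\rangle^t\in\Lambda^\times$. Consider a point of $Y_0(Np)$, with elliptic curve $A$ and subgroup $H$ of order $p$. Put
$$\mathbb T=\{v\in T_pA: v\bmod p\notin H\}\simeq\ZZ_p^\times\times\ZZ_p.$$
Consider the functions $\mathbb T\to\Lambda(\br)$ that are homogeneous of degree $2\br$ and are given by a convergent power series on $\{1\}\times\ZZ_p$. Their dual is a profinite \'etale sheaf $\mathscr D$, and $H^1_c(Y_0(Np)_{\overline\QQ},\mathscr D)$ is Stevens' module of families of overconvergent modular symbols; see \cite{AIS,JLZ}.

Over a small affinoid disc $\mathcal U$, the generalised eigenspace of $f_\alpha$ spreads out to a finite free direct summand $\mathbf M=\mathbf M^+\oplus\mathbf M^-$, whose formation commutes with specialisation \cite{Bel}. It is Galois stable. Let $\mathbb H$ be the $\cO(\mathcal U)$-algebra generated on $\mathbf M$ by $\mathbf a=U_p$ and the $T_\ell$ with $\ell\nmid Np$. Let $R$ be the normalisation of an irreducible component of $\mathbb H$, and put $\bV=\mathbf M^*\otimes_{\mathbb H}R$. If $\alpha\ne\beta$, then $\mathbf M^\pm$ has rank one, and the eigenvalues on $\mathbf M^+$ and $\mathbf M^-$ agree at the classical points. So $R=\cO(\mathcal U)$, which is (iii).

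The fibre of $(\mathbf M^\pm)^*$ at a point of $\mathbb H$ is dual to the corresponding eigenspace. At $f_\alpha$ it is a line, by (\textbf{NC}). After shrinking $\mathcal U$, the modules $(\mathbf M^\pm)^*$ are therefore cyclic over $\mathbb H$. We may also assume that the slope is constant and that no point is Eisenstein.

Let $\fX^{\rm cl}$ consist of $y_0$ and the points $y$ with $t(y)\in2(p-1)\ZZ_{>0}$ and $r_y>\ord_p(\alpha)+1$. By the control theorem, the latter are classical cusp forms. They are old at $p$ because their slope is not $r_y$. They are new at $N$ because their eigenspaces of each sign are at most one-dimensional. This gives (i). It also shows that the cyclic modules $\bV^\pm$ have full support, so they are free of rank one.

If $f_y$ has level $N$, we identify $\bV_y$ with $V_{f_y}$ by the transpose of $p$-stabilisation. This is the map $\pi_{1*}-\alpha_y^{-1}\pi_{2*}$, where $\pi_1$ forgets $H$ and $\pi_2$ divides by $H$. If $f_y$ has level $Np$, the identification is tautological.

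\emph{The pairing and the $L$-function.} Choose bases $v^\pm$ of $\bV^\pm$, and define $\langle\,,\rangle$ by $\langle v^+,v^-\rangle=1$. By density, this is a Galois equivariant pairing to $R(1)$. The dual bases are families of eigensymbols. At $y$ they specialise to the lifts of $c_y^\pm\phi^\pm_{f_y}/\Omega^\pm$, for some $c_y^\pm\ne0$. By \eqref{eq_riemann} and \eqref{eq_periods},
$$\langle\,,\rangle_y=\Omega_y\langle\,,\rangle_{f_y},\qquad\Omega_y=\pm\tfrac12D_0^{-r_y}c_y^+c_y^-.$$
The sign is independent of $y$, since the $r_y$ have the same parity. Let $\fL$ be $\pm\frac12D_0^{-\br}$ times the product over $\psi$ of the $\psi$-twisted Mellin transforms of these families at $x^\br\sigma$. The two factors involve opposite signs, because $\epsilon$ is odd. Hence $\fL(y,\sigma)=\Omega_y\mathcal L(f_{y,\alpha_y},\sigma)$.

\emph{The triangulation.} Let $\bD^+$ be the twist by $\chi_{\rm cyc}^{\br+1}$ of the rank-one module with $\varphi=\mathbf a$ and trivial $\Gamma$-action. As $\fX$ is a smooth curve, \cite[Corollary 6.3.9]{KPX} gives a map $\bD^+\to\bD(\bV)$ near $y_0$ that is non-zero in every fibre. At $y\in\fX^{\rm cl}$ this map is given by a generator of $D_{\alpha_y}$. It is saturated there, because $D_{\alpha_y}\cap\Fil^0=0$. After shrinking, it is a triangulation and \eqref{eq_acyclic} holds.

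\emph{The class.} Let $C\subset A_\fa$ be a subgroup of order $p$ that is not $\cO_K$-stable, and equip $A_\fa/C$ with $H=A_\fa[p]/C$. The form $\phi_{C*}Q_\fa$ takes unit values on $\mathbb T$, and it is constant modulo $p$ as a polynomial on $\{1\}\times\ZZ_p$. So $(\phi_{C*}Q_\fa)^\br$ is one of our functions. Summing over $\fa$ and $C$, we obtain a cycle $\widetilde\Delta$, and hence a $G_K$-invariant functional on the first term of
$$0\to H^0(|\widetilde\Delta|,\mathscr D)\to H^1_c(Y_0(Np)_{\overline\QQ}-|\widetilde\Delta|,\mathscr D)\to H^1_c(Y_0(Np)_{\overline\QQ},\mathscr D)\to0.$$
Push out, restrict to $\mathbf M$, and dualise. This gives a class $\AJ(\widetilde\Delta)\in H^1(G_{K,S},\bV)$, whose specialisations are given by \eqref{eq_gysin}. Put $\sZ=\mathbf a^{-1}\AJ(\widetilde\Delta)$.

Consider a point of level $N$, and drop $y$ from the notation. There are $1+\epsilon(p)$ stable subgroups of order $p$, so
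$$\pi_{1*}\widetilde\Delta=T_p\Delta-(1+\epsilon(p))p^r\Delta,\qquad\pi_{2*}\widetilde\Delta=(p-\epsilon(p))p^{2r}\Delta.$$
Hence
$$\sZ_y=\alpha^{-1}\big(\alpha+\beta-(1+\epsilon(p))p^r-\beta+\epsilon(p)p^{2r}\alpha^{-1}\big)z_f=\sE(f_\alpha)z_f.$$
In level $Np$ we have $\widetilde\Delta=U_p\Delta-p^r\Delta$, which gives the same conclusion. Finally, the image of $\sZ$ in the projective module $H^1(K_v,\bD^-)$ vanishes at all points of $\fX^{\rm cl}-\{y_0\}$. So it is zero, and $\sZ\in\Sel(\bV)$.
\end{proof}

\section{The $p$-adic Gross--Zagier formula}

\subsection{Small slope}
Throughout this subsection, assume that $p\nmid N_f$ and $\ord_p(\alpha)<r-1$. Then $\fX$ is a disc, and we index its points by $t$.

\subsubsection{}
By an \emph{$f$-projector} we mean a finite sum $T=\sum_mt_mT_m$, over $m$ prime to $Np$, that acts on $M_{2r+2}(\Gamma_0(Np))$ as the projector onto the span of $f(q)$ and $f(q^p)$. It then acts on $H^1(\overline Y,\sL(1))$ as the projector onto $V_f$.

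By Coleman's classicality theorem \cite{Col96}, the generalised $\alpha$-eigenspace of $U_p$ on overconvergent forms of weight $2r+2$ and tame level $\Gamma_0(N)$ is classical. So $T$ projects it onto the line spanned by $f_\alpha$. Let $g$ be such an overconvergent form, with $f_\alpha$-component $cf_\alpha$. The series $\sum_sa_{p^s}(Tg)X^s=a_1((1-XU_p)^{-1}Tg)$ is meromorphic on $\CC_p$, because $U_p$ is compact, and
\begin{equation}\label{eq_res}
\Res_\alpha\sum_s\sum_mt_m\,a_{mp^s}(g)X^s=c.
\end{equation}
If $g\in S_{2r+2}(\Gamma_0(N))$, then $c=(1-\beta/\alpha)^{-1}(g,f)/(f,f)$.

\subsubsection{}
For $j\in\{r-1,r\}$, put $\Psi_j(t)=\sum_mc_{j,r-j+t}(m)q^m$. By Proposition~\ref{prop_analytic}(ii), this is an overconvergent family of weight $2r+2t+2$. The line spanned by $f_\alpha$ spreads out to a direct summand of rank one of the module of such families \cite{Col97}. After shrinking the disc, its normalised generator specialises to $f_{t,\alpha_t}$ at every $t\in\fX^{\rm cl}$. Let $R_j(t)$ be the coordinate of $\Psi_j(t)$ along this generator. It is an analytic function.

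By Lemma~\ref{lem_sign}, $\Psi_r(0)=0$. So $\Psi_r(t)/t$ is again an overconvergent family. Its value at $t=0$ is $\sum_m\dot c(m)q^m$, and the $f_\alpha$-component of this form is $R_r'(0)f_\alpha$. Put
$$\Xi(f_\alpha)=\frac{-|D_0|^r\alpha^\nu}{(1-\beta/\alpha)(1-p^{2r}/\alpha^2)}.$$
Directly from the definitions,
\begin{equation}\label{eq_Xi}
(1-\beta/\alpha)\,Z_w(\alpha^{-1})\,\Xi(f_\alpha)\,e_w(f_\alpha)=-|D|^r.
\end{equation}

\begin{proposition}\label{prop_R}
We have $R_r'(0)=\binom{2r}{r}\,\Xi(f_\alpha)\,\mathcal L'(f_\alpha)$.
\end{proposition}

\begin{proof}
Let $t\in\fX^{\rm cl}$, and suppose that $w=r-j+t\ge1$. Note that $j>\ord_p(\alpha_t)$. Apply \eqref{eq_res}, for the form $f_t$, both to $\Psi_j(t)$ and to the form $\Theta$ of Proposition~\ref{prop_analytic}(i). Lemma~\ref{lem_euler} compares the two residues. Together with \eqref{eq_Xi}, it gives
\begin{equation}\label{eq_Rj}
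R_j(t)=\tbinom{2r+2t}{j}\,\Xi(f_{t,\alpha_t})\,\mathcal L(f_{t,\alpha_t},x^w).
\end{equation}
Neither $\Xi(f_{t,\alpha_t})$ nor $\Omega_t$ depends on $j$. So the identity
$$\tbinom{2r+2t}{r-1}\,R_r(t)\,\fL(t,x\langle x\rangle^t)=\tbinom{2r+2t}{r}\,R_{r-1}(t)\,\fL(t,\langle x\rangle^t)$$
holds for all non-zero $t\in\fX^{\rm cl}$, and hence on the whole disc.

The function $\fL(t,1)$ vanishes on $\fX^{\rm cl}$, so it vanishes identically. The derivative of $\fL(t,\langle x\rangle^t)$ at $t=0$ is therefore $\Omega_0\mathcal L'(f_\alpha)$. Differentiate the identity at $t=0$, and use \eqref{eq_Rj} to evaluate $R_{r-1}(0)$. We obtain
$$R_r'(0)\,\mathcal L(f_\alpha,x)=\tbinom{2r}{r}\,\Xi(f_\alpha)\,\mathcal L(f_\alpha,x)\,\mathcal L'(f_\alpha).$$
Finally, $\mathcal L(f_\alpha,x)\ne0$. Indeed, $e_1(f_\alpha)\ne0$ by the assumption on the slope, and $r+2$ lies in the region where the Euler product of $L(f_{/K},s)$ converges absolutely.
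\end{proof}

\begin{proposition}\label{prop_small}
The formula \eqref{eq_main} holds if $p\nmid N_f$ and $\ord_p(\alpha)<r-1$.
\end{proposition}

\begin{proof}
The newform $f\otimes\epsilon$ has level $ND^2$, so it differs from $f$. Hence there is an inert prime $\ell_0\nmid Np$ with $a_{\ell_0}(f)\ne0$. By strong multiplicity one, there is an $f$-projector that involves only indices prime to $\ell_0$. Multiply it by $a_{\ell_0}(f)^{-1}T_{\ell_0}$. We obtain an $f$-projector $T=\sum_mt_mT_m$ in which $\ell_0$ exactly divides every index $m$. In particular, $r_K(mp^s)=0$ for all $s$.

Put $a=T\Delta$. Then $\AJ(a)=z_f$, and the points of $a$ have conductor divisible by $\ell_0$ and prime to $p$. Thus $a$ is disjoint from every $T_{p^s}\Delta$, and
$$\frac{h_\alpha(z_f,z_f)}{(1-\alpha X)(1-\beta X)}=\sum_s\sum_vh_v(a,T_{p^s}\Delta)X^s.$$
By Proposition~\ref{prop_p}, the places above $p$ may be omitted, up to $\sim$. For $v\nmid p$, the correspondence $T_{p^s}$ is finite \'etale and self-adjoint, so $(T_m\Delta\cdot T_{p^s}\Delta)_v=(T_{mp^s}\Delta\cdot\Delta)_v$. Lemma~\ref{lem_away}, Proposition~\ref{prop_geometric} and Lemma~\ref{lem_euler} now give
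$$\frac{h_\alpha(z_f,z_f)}{(1-\alpha X)(1-\beta X)}\sim-u^2\tbinom{2r}{r}^{-1}Z_0(X)\sum_s\sum_mt_m\,\dot c(mp^s)X^s.$$
Apply $\Res_\alpha$. By \eqref{eq_res}, Proposition~\ref{prop_R} and \eqref{eq_Xi},
$$h_\alpha(z_f,z_f)=-u^2(1-\beta/\alpha)\,Z_0(\alpha^{-1})\,\Xi(f_\alpha)\,\mathcal L'(f_\alpha)=\frac{u^2|D|^r}{e_0(f_\alpha)}\,\mathcal L'(f_\alpha).$$
This is \eqref{eq_main}.
\end{proof}

\subsection{The formula in families}

\begin{theorem}\label{thm_family}
In the situation of Proposition~\ref{prop_family}, the following equality holds in $R$:
$$\frac{d}{ds}\fL(\,\cdot\,,\langle x\rangle^s)\Big|_{s=0}=\frac{h(\sZ,\sZ)}{u^2\,\mathbf a^\nu\,|D_0|^{\br}}.$$
\end{theorem}

\begin{proof}
By Proposition~\ref{prop_family}(ii), the values of the two sides at $y\in\fX^{\rm cl}$ are $\Omega_y$ times the two sides of \eqref{eq_main} for $f_{y,\alpha_y}$. For $y\ne y_0$ they agree, by Proposition~\ref{prop_small}. These points are Zariski dense in the reduced curve $\fX$.
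\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
If $\alpha\ne p^r$, evaluate Theorem~\ref{thm_family} at $y_0$ and divide by $\Omega_{y_0}$.

If $\alpha=p^r$, then $p\mid N_f$, because otherwise $\alpha$ has complex absolute value $p^{r+1/2}$. So $p$ splits in $K$. By \eqref{eq_MTT}, both factors of $L_p(f_{\alpha/K},s)$ vanish at $s=r+1$. The left side of \eqref{eq_main} is therefore zero, and so is $\sE(f_\alpha)$.
\end{proof}

\end{document}
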